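\documentclass[12pt]{amsart}
\usepackage{tikz}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Pinwheel tilings, pattern equivariant waves, and the absence of diffraction rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the diffraction measure of the Conway--Radin pinwheel
tiling gives zero mass to every circle of positive radius. This settles
Grimm's problem of finding the positions and intensities of its sharp
rings: contrary to what had been expected, there are none. More
generally, no spectral measure of the pinwheel dynamical system charges
a circle. A ring would give a solution of the Helmholtz equation that is
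nearly determined by the supertiles. We show that such a solution is
nearly periodic at every large scale, and that its periodic structures
at different scales are incompatible.
\end{abstract}

\maketitle

\section{Introduction}
The diffraction pattern of a solid is modeled by a positive measure
$\hat\gamma$, the Fourier transform of its autocorrelation. The atoms of
$\hat\gamma$ are the Bragg peaks. When a crystal is ground to a powder,
its grains take all orientations and each peak is spread over a circle.
A circle $\{|k|=r\}$, $r>0$, of positive $\hat\gamma$-measure is called
a {\em sharp ring}. Can a single, perfectly ordered structure diffract
like a powder?

The standard candidate is the pinwheel tiling of Conway and Radin
\cite{R1}. It is generated by a substitution on one triangle, and its
tiles appear in a uniformly distributed set of orientations \cite{R2}.
Moody, Postnikoff and Strungaru \cite{MPS} proved that its diffraction
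is rotation invariant, so the only Bragg peak is at the origin.
Frettl\"oh \cite{Fr} extended this to a large class of substitutions.
Baake, Frettl\"oh and Grimm \cite{BFG} showed that the control points of
the pinwheel lie on countably many rotated square lattices. They
compared its diffraction with the powder diffraction of $\Z^2$, and gave
arguments in favor of sharp rings. Numerical computations
\cite{BFG,GD} do show ring-like features. In the Oberwolfach list of
open problems on quasicrystals \cite[Problem 2.3.1]{Open}, Grimm asked
for the positions and intensities of the sharp rings. To our knowledge
it was not known, for any radius, whether a ring is present. Our main
result gives the answer for all radii.

\begin{thm}\label{main}
The diffraction measure of the pinwheel tiling satisfies
$$\hat\gamma(\{k:|k|=r\})=0\qquad\mbox{for every }r>0.$$
This holds whether the scatterers are placed at the control points, at
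the vertices, or according to any other rule that is continuous and
commutes with translations.
\end{thm}

Thus the total intensity scattered into the disk of radius $r$ is a
continuous function of $r$. We deduce Theorem~\ref{main} from a
statement about the hull $\Omega$ and its invariant measure $\mu$.

\begin{thm}\label{main2}
For the translation action on $L^2(\Omega,\mu)$, every spectral measure
vanishes on every circle $\{|k|=r\}$, $r>0$. Consequently, the constants
form the only irreducible subrepresentation of the Euclidean group in
$L^2(\Omega,\mu)$.
\end{thm}

Our strategy has a parallel in the work of Kellendonk and Sadun \cite{KS} on
Meyer sets. They trace sharp spectrum back to a torus. A plane wave that
is nearly determined by the local pattern (is weakly pattern
equivariant) is an eigenfunction, and enough such waves make the hull a
bundle over a torus. They also use this principle to exclude topological
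eigenvalues, by exhibiting at all scales patches that put conflicting
demands on the phase of the wave. Their theorems require finite local
complexity with respect to translations, which the pinwheel lacks.

For a ring, the plane wave must be replaced by an arbitrary solution of
the Helmholtz equation. Such a solution has no phase that can be
compared at two distant points. It can, however, be compared with
another solution along a straight line, and four small patches of the
pinwheel allow enough comparisons to recover a torus. On a supertile of
high order, the solution must be close to a function that is periodic
for a square lattice and symmetric under the reflections of that lattice
(Theorem~\ref{thm-periodic}). The conflict is that the lattice turns by
an irrational angle from one order to the next.

Two tools are borrowed from elsewhere. Approximating eigenfunctions on
supertiles goes back to Host \cite{Host} and Solomyak \cite{Sol}, and
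the use of square-summable martingale errors for this purpose is in the
work of Bressaud, Durand and Maass \cite{BDM}. The comparison along
lines is a simple case of semiclassical propagation \cite{Zw}, which we
prove in the form needed.

Grimm also asked whether $\hat\gamma$ has an absolutely continuous part
\cite[Problem 2.3.2]{Open}. We do not answer that question.

\section{Preliminaries}\label{sec-prelim}
We identify $\R^2$ with $\C$ and $\Z^2$ with $\Z[i]$. Let $T$ be the
closed triangle with vertices $0$, $2$ and $i$. It has area $1$. Put
$\tau=2+i$. The pinwheel substitution divides $\tau T$ into the five
triangles $C_j=g_j(T)$ of Figure~\ref{fig}, where
\begin{gather*}
g_1(z)=2i-i\bar z,\qquad g_2(z)=i+\bar z,\qquad g_3(z)=2+2i+\bar z,\\
g_4(z)=i+z,\qquad g_5(z)=2+2i-z.
\end{gather*}
Let $G$ be the group of all isometries that preserve $\Z^2$, and let
$G^+$ be its orientation preserving subgroup. Each $g_j$ belongs to $G$.

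\begin{figure}[ht]
\begin{tikzpicture}[scale=1.2]
\draw (0,0)--(4,2)--(-1,2)--cycle;
\draw (0,0)--(0,2)--(2,1);
\draw (0,1)--(2,1)--(2,2);
\node at (-0.32,1.55) {$C_1$};
\node at (0.5,0.68) {$C_2$};
\node at (2.55,1.7) {$C_3$};
\node at (0.5,1.3) {$C_4$};
\node at (1.5,1.7) {$C_5$};
\node[below] at (0,0) {$0$};
\node[right] at (4,2) {$4+2i$};
\node[left] at (-1,2) {$-1+2i$};
\node[below right] at (2,1) {$2+i$};
\end{tikzpicture}

\bigskip
\begin{tikzpicture}[scale=0.62]
\draw (-2,0)--(0,1)--(2,0)--(0,-1)--cycle;
\draw (-2,0)--(2,0); \draw (0,-1)--(0,1);
\node at (0,-1.7) {(a)};
\begin{scope}[shift={(3.2,-0.5)}]
\draw (0,0) rectangle (2,1); \draw (0,1)--(2,0);
\node at (1,-1.2) {(b)};
\end{scope}
\begin{scope}[shift={(7.4,-1)}]
\draw (0,0)--(2,1)--(0,2)--(-1,2)--cycle;
\draw (0,0)--(0,2); \draw (0,1)--(2,1);
\node at (0.5,-0.7) {(c)};
\end{scope}
\begin{scope}[shift={(11.6,0)}]
\draw (0,0)--(2,-1)--(4,0)--cycle; \draw (2,0)--(2,-1);
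\draw (-1,0)--(1,1)--(3,0)--cycle; \draw (1,0)--(1,1);
\node at (1.5,-1.7) {(d)};
\end{scope}
\end{tikzpicture}
\caption{The substitution, and the four patches of Lemma~\ref{lem-legal}.}
\label{fig}
\end{figure}

A {\em tile of order $m\in\Z$} is a triangle $t=g(T)$, where $g$ is a
similarity of ratio $5^{m/2}$, possibly reversing orientation. Since $T$
has no symmetry, $t$ determines $g$. The {\em children} of $t$ are the
five tiles $g(\tau^{-1}C_j)$, and iterating gives its {\em descendants}.
The {\em lattice} of $t$ is the point set $\Lambda(t)=g(\Z^2)$. The five
children all have the same lattice, $g(\tau^{-1}\Z^2)$. A finite set of
tiles of equal order is a {\em legal patch} if its members are all
descendants of one tile.

The hull $\Omega$ consists of the tilings by tiles of order $0$ all of
whose finite patches are legal. We use two standard facts about it
\cite{R1,R2,HRS,MPS}.
\begin{enumerate}
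\item $\Omega$ is compact and carries a unique translation invariant
probability measure $\mu$. By uniqueness, $\mu$ is also invariant under
$O(2)$.
\item For each $n\geq0$, each $\TT\in\Omega$ can be grouped in exactly
one way into tiles of order $n$ that form an element of
$5^{n/2}\Omega$. These {\em $n$-supertiles} depend continuously on
$\TT$, and they are the children of the $(n+1)$-supertiles.
\end{enumerate}

Translations act on $L^2(\Omega,\mu)$ by $U_xF(\TT)=F(\TT-x)$. The
spectral measure $\sigma_F$ is defined by
$\langle U_xF,F\rangle=\int e^{2\pi ik\cdot x}\,d\sigma_F(k)$. From now
on we fix $r>0$ and put
$$\lambda=2\pi r,\qquad \lambda_n=5^{n/2}\lambda .$$
Let $H_r$ be the spectral subspace of the circle $\{|k|=r\}$. The
generators $\partial_1,\partial_2$ of the translations are bounded on
$H_r$, and $\Delta=\partial_1^2+\partial_2^2$ acts there as
$-\lambda^2$. Our aim is to prove that $H_r=0$.

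Throughout, $\chi$ denotes one of two characters of the group of
similarities: the trivial character, or the sign of the determinant.
Define $L:L^2(T)\to L^2(T)$ by
\begin{equation}\label{eq-L}
(L\varphi)(\tau^{-1}g_jz)=\chi(g_j)\,\varphi(z),\qquad z\in T,\quad j=1,\dots,5.
\end{equation}
This isometry places a copy of $\varphi$ on each child of $T$. Finally,
let $V\subset L^2(T)$ be the space of restrictions to $T$ of locally
square integrable functions $W$ on $\R^2$ with
$$W\circ\eta=\chi(\eta)\,W\qquad\mbox{for all }\eta\in G.$$
The $G$-images of $T$ cover the plane, so we may identify $W$ with its
restriction.

\section{Waves and lines}
A {\em wave} is a sequence $w=(w_n)_{n\geq0}$ of functions on $\R^2$
such that
$$\Delta w_n+\lambda_n^2w_n=0,\qquad \|w_n\|_{L^2(B(z,1))}\leq C(1+|z|),$$
with $C$ independent of $n$ and $z$. A sequence of functions $(w_n)$ is
{\em negligible on} a set $O$ if
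$$\sum_n\|w_n\|^2_{L^2(O)}<\infty .$$

For $a\in C_c^\infty(\R^2\setminus\{0\})$, let $a(D/\lambda_n)$ be the
corresponding Fourier multiplier, where $D=-i\nabla$. It is convolution
with a Schwartz function, so it can be applied to $w_n$. A wave $w$ is
{\em quiet along} a line $\ell$ if the following holds for each
$x\in\ell$ and each unit vector $\omega$ parallel to $\ell$. There are
neighborhoods $U$ of $x$ in $\R^2$ and $I$ of $\omega$ in $S^1$ such
that the sequence $(a(D/\lambda_n)w_n)$ is negligible on $U$ for every
$a$ supported in the cone over $I$.

The waves that are quiet along $\ell$ form a vector space. We write
$w\sim_\ell w'$ if $w-w'$ is quiet along $\ell$. This is an equivalence
relation.

\begin{lem}\label{lem-lines}
Let $w$ be a wave.
\begin{enumerate}
\item If $w$ is negligible on an open set that meets $\ell$, then $w$
is quiet along $\ell$.
\item If $w$ is quiet along every line that meets a compact set $K$,
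then $w$ is negligible on $K$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $O$ be the open set. Given $x$ and $\omega$, choose $s\in\R$
with $x+s\omega\in O$. Choose a bounded neighborhood $U$ of $x$ and a
neighborhood $I$ of $\omega$ such that the closure of $U+sI$ lies in
$O$. For $a$ supported in the cone over $I$, put
$$b_n(\xi)=a(\xi)\,e^{is\lambda_n(|\xi|-1)} .$$
Then $a-b_n$ is $|\xi|^2-1$ times a test function, and so
$a(D/\lambda_n)w_n=b_n(D/\lambda_n)w_n$. The operator
$b_n(D/\lambda_n)$ has norm at most $\|a\|_\infty$ on $L^2(\R^2)$, and
its kernel is
$$K_n(y,z)=\Big(\frac{\lambda_n}{2\pi}\Big)^2\int a(\xi)\,
e^{i\lambda_n((y-z)\cdot\xi+s|\xi|-s)}\,d\xi .$$
For $y\in U$, $z\notin O$ and $\xi$ in the support of $a$, the gradient
$y+s\xi/|\xi|-z$ of the phase has length at least $c(1+|z|)$, for some
$c>0$. Integrating by parts five times gives
$|K_n(y,z)|\leq C\lambda_n^{-3}(1+|z|)^{-5}$ for such $y$ and $z$. We
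split $w_n$ into its parts on $O$ and off $O$, and use the growth bound
on the second part. The result is
$$\|a(D/\lambda_n)w_n\|_{L^2(U)}\leq\|a\|_\infty\|w_n\|_{L^2(O)}+C'\lambda_n^{-3}.$$
The right hand side is square summable.

(2) Fix $x\in K$. Every unit vector is parallel to a line through $x$.
By compactness, finitely many of the resulting neighborhoods $I$ cover
$S^1$, and we may take the same $U$ for all of them. Choose functions
$a_j$ supported in the corresponding cones, with $\sum_ja_j=1$ near
$S^1$. Then $w_n=\sum_ja_j(D/\lambda_n)w_n$, so $w$ is negligible on
$U$. Finitely many such sets $U$ cover $K$.
\end{proof}

\section{Pattern equivariant waves}
We call a wave $u$ {\em pattern equivariant} (with character $\chi$) if
\begin{equation}\label{eq-PE}
\sum_n\|u_{n+1}-Lu_n\|^2_{L^2(T)}<\infty ,
\end{equation}
where $Lu_n$ means $L$ applied to $u_n|_T$. In words, $u_{n+1}$ looks
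nearly like $u_n$ on each child of $T$. This is a mean square analogue
of the weak pattern equivariance of plane waves in \cite{KS}. In this
section we show that a ring produces such a wave.

\begin{lem}\label{lem-sym}
If $H_r\neq0$, then for one of the two characters $\chi$ there is a
nonzero $F\in H_r$ with $F(\rho\TT)=\chi(\rho)F(\TT)$ for all
$\rho\in O(2)$.
\end{lem}
\begin{proof}
The group $O(2)$ preserves $H_r$. So $H_r$ is the orthogonal sum of the
subspaces $H_{r,l}$, $l\in\Z$, on which rotation by $\alpha$ acts as
$e^{il\alpha}$. One of the operators $\partial_1\pm i\partial_2$ raises
$l$ by one and the other lowers it by one. Their product is
$-\lambda^2$, so both are injective. Hence $H_{r,0}\neq0$. A reflection
acts on $H_{r,0}$ as an involution, and we take $F$ to be an
eigenvector.
\end{proof}

\begin{prop}\label{prop-wave}
Let $F$ and $\chi$ be as in Lemma~\ref{lem-sym}. There is a pattern
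equivariant wave $u$ whose restrictions $\varphi_n=u_n|_T$ satisfy
$$\varphi_n=L^*\varphi_{n+1},\qquad \lim_{n\to\infty}\|\varphi_n\|=\|F\| .$$
If $\chi$ is trivial, then also $\int_T\varphi_n=0$ for all $n$.
\end{prop}
\begin{proof}
For a compactly supported $\varphi\in L^2(\R^2)$, define
$$S_n\varphi(\TT)=\sum_g\chi(g)\,\varphi(g^{-1}(0)),$$
where $g(T)$ runs over the $n$-supertiles of $\TT$. There are $5^{-n}$
of these per unit area, and each $g$ multiplies areas by $5^n$.
Averaging over the translations in a large ball therefore gives
\begin{equation}\label{eq-mean}
\int_\Omega\sum_g h(g^{-1}(0))\,d\mu=\int_{\R^2}h
\end{equation}
for bounded $h\geq0$ of compact support, and then for all Borel
$h\geq0$ by monotone convergence.

Suppose that $\varphi$ is supported in $B(z,1)$. The supertiles that
contribute to $S_n\varphi$ lie within distance $5^{n/2}(|z|+3)$ of the
origin, so there are at most $\pi(|z|+3)^2$ of them. By the
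Cauchy--Schwarz inequality and (\ref{eq-mean}),
$\|S_n\varphi\|^2\leq\pi(|z|+3)^2\|\varphi\|^2$. Hence there is a
locally square integrable function $u_n$ on $\R^2$ with
$$\int u_n\bar\varphi=\langle F,S_n\varphi\rangle\qquad\mbox{for all }\varphi,$$
and it satisfies the growth bound required of a wave. For smooth
$\varphi$ we have
$S_n\varphi(\TT-x)=\sum_g\chi(g)\varphi(g^{-1}(x))$, and so
$\Delta S_n\varphi=5^{-n}S_n\Delta\varphi$. Since
$\Delta F=-\lambda^2F$, it follows that $\Delta u_n+\lambda_n^2u_n=0$.
Thus $u=(u_n)$ is a wave.

Now restrict $S_n$ to $L^2(T)$. For almost every $\TT$, only the
supertile containing the origin contributes. So $S_n$ is an isometry by
(\ref{eq-mean}), and $\varphi_n=S_n^*F$. Definition (\ref{eq-L}) gives
$S_n=S_{n+1}L$, and therefore $\varphi_n=L^*\varphi_{n+1}$. The
functions $S_n\varphi_n$ are the orthogonal projections of $F$ onto an
increasing sequence of subspaces. Their successive differences are
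orthogonal, so
$$\sum_n\|\varphi_{n+1}-L\varphi_n\|^2
=\sum_n\|S_{n+1}\varphi_{n+1}-S_n\varphi_n\|^2\leq\|F\|^2 .$$
This is (\ref{eq-PE}).

To find the limit of $\|\varphi_n\|$, let $\mathcal F_n$ be the
$\sigma$-algebra generated by the $n$-supertile $g(T)$ that contains the
origin. This supertile determines all the tiles inside it. For fixed
$R$, it contains $B(0,R)$ with probability tending to $1$, by
(\ref{eq-mean}). So the $\mathcal F_n$ increase to the Borel
$\sigma$-algebra modulo null sets, and $E(F|\mathcal F_n)\to F$.
Conditional expectation onto $\mathcal F_n$ commutes with $O(2)$, and
the point $g^{-1}(0)$ determines $g$ up to left multiplication by
$O(2)$. Hence $E(F|\mathcal F_n)$ has the form
$\chi(g)\varphi(g^{-1}(0))$, and so lies in $S_nL^2(T)$. It follows that
$S_n\varphi_n\to F$.

Finally, if $\chi$ is trivial then $S_n1_T=1$. So
$\int_T\varphi_n=\langle F,1\rangle$, which vanishes because $r>0$.
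\end{proof}

\section{From patches to periodicity}
This section contains the geometric part of the argument.

\begin{thm}\label{thm-periodic}
If $u$ is a pattern equivariant wave, then
$$\sum_n\dist(u_n|_T,V)^2<\infty,$$
where the distance is taken in $L^2(T)$.
\end{thm}

Fix such a wave $u$. To a tile $t=g(T)$ of order $m$ we attach the
sequence
$$w^t_n=\chi(g)\,u_{n+m}\circ g^{-1},$$
with $w^t_n=0$ if $n+m<0$. The shift of the index compensates for the
ratio of $g$, so $w^t$ is a wave. It is defined on the whole plane, not
only on $t$. Condition (\ref{eq-PE}) says that $w^t-w^{t'}$ is
negligible on $t'$ whenever $t'$ is a child of $t$. By induction, the
same holds for every descendant $t'$.

For each legal patch $P$, choose a common ancestor $\hat t$ of its
tiles and put $w^P=w^{\hat t}$. Then $w^P-w^t$ is negligible on $t$ for
every $t\in P$. Lemma~\ref{lem-lines}(1) now gives the rule that we will
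use repeatedly:
\begin{equation}\label{eq-rule}
\parbox{0.8\textwidth}{if $P$ and $P'$ are legal patches, and $\ell$
meets the interior of the union of their common tiles, then
$w^P\sim_\ell w^{P'}$.}
\end{equation}
Here a single tile $t$ counts as a patch, with the wave $w^t$.

\subsection{Four legal patches}
A {\em diamond} consists of a tile and its images under the reflections
in its two legs. At order $0$ it is a rhombus, whose long diagonal has
length $4$ and whose short diagonal has length $2$.

\begin{lem}\label{lem-legal}
The following patches of order $0$ are legal (see Figure~\ref{fig}).
\begin{enumerate}
\item[(a)] A diamond.
\item[(b)] Two tiles that form a $1\times2$ rectangle.
\item[(c)] The two tiles of a diamond on one side of its short
diagonal, together with a tile on the other side that has this diagonal
as its long leg.
\item[(d)] Given two diamonds with collinear long diagonals and centers
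at distance $1$: the two tiles of the first on one side of the common
line, together with the two tiles of the second on the other side.
\end{enumerate}
\end{lem}
\begin{proof}
Each item describes a single patch up to congruence, so one occurrence
of each is enough. Patch (b) is $\{C_4,C_5\}$, and patch (c) is
$\{C_1,C_2,C_4\}$.

The tiles $C_3$ and $C_5$ form the lower half of the diamond centered at
$2+2i$. Its long diagonal lies on the hypotenuse of $\tau T$. The half
turn about the midpoint of that hypotenuse is $z\mapsto3+4i-z$, and it
carries $\{C_3,C_5\}$ to the upper half of the diamond centered at
$1+2i$. So substituting patch (b) produces patch (d).

The tiles $C_2$ and $C_4$ are mirror images across their long legs. The
long leg of $\tau T$ contains the hypotenuse of $C_2$. So substituting
$\{C_2,C_4\}$ produces two tiles that are mirror images across their
common hypotenuse. Substituting these produces a copy of $\{C_3,C_5\}$
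together with its mirror image, which is patch (a).
\end{proof}

\subsection{Comparing tiles along a line}
\begin{lem}\label{lem-same}
If the tiles $t$ and $t'$ have the same lattice and $\ell$ meets the
interiors of both, then $w^t\sim_\ell w^{t'}$.
\end{lem}
\begin{proof}
We use only (\ref{eq-rule}) and Lemma~\ref{lem-legal}, so we are free to
change coordinates by a similarity. We may thus assume that the lattice
is $\Z^2$ and that $\ell$ is the line $y=y_0+sx$, with $0\leq s\leq1$.
Put $y_j=y_0+sj$.

Each tile with lattice $\Z^2$ belongs to a diamond centered at a point
$p\in\Z^2$. We write $X(p)$ for the diamond with horizontal long
diagonal, and $Y(p)$ for the one with vertical long diagonal. Call a
diamond {\em active} if $\ell$ meets its interior, and call two diamonds
{\em equivalent} if their waves are related by $\sim_\ell$. By
(\ref{eq-rule}), it suffices to show that all active diamonds are
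equivalent.

If $|x|+|y|/2<1$, then $|y-sx|<2$. Hence $Y(j,m)$ is active exactly when
$|y_j-m|<2$, that is, when $\ell$ crosses its open long diagonal. For
fixed $j$, the integers $m$ with this property are consecutive. If
$Y(j,m)$ and $Y(j,m+1)$ are both active, then $\ell$ meets the interior
of the left half of the first and of the right half of the second. These
halves form a patch of type (d). Two applications of (\ref{eq-rule})
show that the diamonds are equivalent. So all active diamonds $Y(j,m)$
with the same $j$ are equivalent.

Next we pass from $j$ to $j+1$. Choose the integer $m$ with
$m<y_j\leq m+1$. Since $y_j<m+2$ and $y_{j+1}>m$, the line $\ell$
crosses the open segment from $(j,m+2)$ to $(j+1,m)$. This segment cuts
the rectangle $[j,j+1]\times[m,m+2]$ into a tile of $Y(j,m)$ and a tile
of $Y(j+1,m+2)$, and $\ell$ meets the interiors of both. By patch (b),
these two diamonds are active and equivalent. Therefore all active
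diamonds of the form $Y(p)$ are equivalent.

Finally, suppose that $X(p)$ is active. If $\ell$ crosses its open short
diagonal, we use patch (c). That diagonal is the long leg of two tiles
of $Y(p+(0,1))$, so this diamond is active and equivalent to $X(p)$.

Otherwise $\ell$ passes on or above the top vertex of $X(p)$, or on or
below the bottom vertex. Consider the first case. The center $p$ lies
strictly below $\ell$, and as $s\geq0$, only the left vertex $p-(2,0)$
can lie strictly above it. Since $X(p)$ is active, that vertex does lie
strictly above. So $\ell$ crosses the open segment from $p-(2,0)$ to
$p$. This segment is the short diagonal of $Y(p-(1,0))$, and it is the
long leg of two tiles of $X(p)$. By patch (c), $Y(p-(1,0))$ is active
and equivalent to $X(p)$. The second case is the same, with
$Y(p+(1,0))$.
\end{proof}

The rectangle construction in this proof shows that, for each lattice
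$\Lambda$ of a tile, every line meets the interior of some tile with
lattice $\Lambda$. We may therefore define $[\Lambda]_\ell$ to be the
$\sim_\ell$-class of $w^t$, for any tile $t$ with $\Lambda(t)=\Lambda$
whose interior meets $\ell$.

\begin{lem}\label{lem-child}
If $t'$ is a child of $t$, then $[\Lambda(t')]_\ell=[\Lambda(t)]_\ell$
for every line $\ell$.
\end{lem}
\begin{proof}
We may take $t=T$. An element $\eta\in G^+$ has the form
$z\mapsto i^kz+p$ with $p\in\Z[i]$, so it preserves both $\Z^2$ and
$\tau^{-1}\Z^2$. Thus $\eta T$ has the same lattice as $T$, and its
children have the same lattice as $t'$. If $\ell$ meets the interior of
a child $t''$ of $\eta T$, then $w^{\eta T}\sim_\ell w^{t''}$ by
Lemma~\ref{lem-lines}(1), and we are done. So it is enough to move
$\ell$, by an element of $G^+$, to a line that meets the interior of a
child of $T$.

If $\ell$ contains no point of $\Z^2$, then it crosses some open unit
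edge of the square grid. Move this edge to the real interval $(0,1)$,
which is the open hypotenuse of the child $\tau^{-1}C_2$.

If $\ell$ contains a point of $\Z^2$, move that point to $1$. After
multiplying by $\tau$, we have a line through the vertex $2+i$ in
Figure~\ref{fig}. It meets the interior of one of $C_2,\dots,C_5$ unless
its direction is $1$, $i$, $2+i$ or $2-i$. The line with direction $1$
meets the interior of $C_1$. No two of the other three directions are
perpendicular. So either our line or its quarter turn about the vertex
has the required property.
\end{proof}

The last lemma lets us treat lines that touch a tile only on its
boundary.

\begin{lem}\label{lem-overlap}
If $t$ and $t'$ have the same lattice, then $w^t-w^{t'}$ is negligible
on $t\cap t'$.
\end{lem}
\begin{proof}
Some descendant of $T$ lies in the interior of $T$, since the diameters
of the descendants tend to zero. By similarity, $t$ has an ancestor
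$\hat t$ that contains it in its interior. Choose $\hat t'$ for $t'$ in
the same way.

Let $\ell$ be any line that meets the compact set $t\cap t'$. It meets
the interior of $\hat t$, so $w^{\hat t}\in[\Lambda(\hat t)]_\ell$. By
Lemma~\ref{lem-child}, applied once for each generation, this class is
$[\Lambda(t)]_\ell$. Likewise
$w^{\hat t'}\in[\Lambda(t')]_\ell=[\Lambda(t)]_\ell$. Thus
$w^{\hat t}-w^{\hat t'}$ is quiet along every such line, and by
Lemma~\ref{lem-lines}(2) it is negligible on $t\cap t'$. So are
$w^{\hat t}-w^t$ and $w^{\hat t'}-w^{t'}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-periodic}]
The tiles with lattice $\Z^2$ are the triangles $\eta T$, $\eta\in G$.
They form a locally finite cover of the plane. Let $W_n(z)$ be the
average of $w^t_n(z)$ over those of them that contain $z$. Since
$w^{\eta t}_n=\chi(\eta)\,w^t_n\circ\eta^{-1}$, we have $W_n\in V$. Also
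$w^T=u$, so on $T$
$$|W_n-u_n|\leq\sum_t1_{t\cap T}\,|w^t_n-w^T_n| .$$
The sum has finitely many nonzero terms, and each is negligible by
Lemma~\ref{lem-overlap}.
\end{proof}

\section{Periodic functions under the substitution}
We now show that a function cannot stay close to $V$ at all orders
without losing its norm.

The triangle $T$ and its image under $z\mapsto2+i-z$ form a rectangle
that covers the torus $\R^2/\Z^2$ twice. Hence
\begin{equation}\label{eq-torus}
\int_Th=\int_{\R^2/\Z^2}h\qquad\mbox{if $h$ is $\Z^2$-periodic and }h(-z)=h(z).
\end{equation}
Elements of $V$ are periodic and even, since translations and
$z\mapsto-z$ preserve orientation. So $V$ is a closed subspace of both
$L^2(T)$ and $L^2(\R^2/\Z^2)$, with the same norm. Let $\Pi$ be the
orthogonal projection of $L^2(T)$ onto $V$, and define an operator on
$L^2(\R^2/\Z^2)$ by
$$QW(z)=\tfrac12\big(W(\tau z)+W(\bar\tau z)\big).$$

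\begin{lem}\label{lem-Q}
If $W\in V$, then $QW\in V$ and $\Pi LW=QW$. If in addition $W$ has mean
zero, then $\|Q^NW\|\to0$.
\end{lem}
\begin{proof}
The function $QW$ is periodic and invariant under $z\mapsto iz$.
Replacing $z$ by $\bar z$ exchanges its two terms and multiplies them by
the value of $\chi$ on complex conjugation. So $QW\in V$.

Since every $g_j$ lies in $G$, (\ref{eq-L}) gives $LW(z)=W(\tau z)$ on
$T$. For $W'\in V$, (\ref{eq-torus}) then gives
$$\langle LW,W'\rangle=\int_{\R^2/\Z^2}W(\tau z)\overline{W'(z)}\,dz .$$
The change of variable $z\mapsto\bar z$ shows that the integral is
unchanged when $\tau$ is replaced by $\bar\tau$. It therefore equals
$\langle QW,W'\rangle$, which proves that $\Pi LW=QW$.

For $\kappa\in\Z[i]$, let
$e_\kappa(z)=\exp(2\pi i\operatorname{Re}(\bar\kappa z))$. Then
$$Q^Ne_\kappa=2^{-N}\sum_{m=0}^N\binom Nm\,e_{\kappa\tau^m\bar\tau^{N-m}} .$$
The Gaussian primes $\tau$ and $\bar\tau$ are not associates, so for
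$\kappa\neq0$ these $N+1$ characters are distinct. Thus
\begin{equation}\label{eq-decay}
\|Q^Ne_\kappa\|^2=4^{-N}\binom{2N}{N}\longrightarrow0 .
\end{equation}
The operator $Q$ is an average of two isometries, so $\|Q\|\leq1$. The
convergence therefore extends to the closed span of the $e_\kappa$ with
$\kappa\neq0$.
\end{proof}

\begin{prop}\label{prop-zero}
Let $(\varphi_n)$ be a bounded sequence in $L^2(T)$ with
$\varphi_n=L^*\varphi_{n+1}$ and $\sum_n\dist(\varphi_n,V)^2<\infty$. If
$\chi$ is trivial, suppose also that each $\varphi_n$ has mean zero.
Then $\|\varphi_n\|\to0$.
\end{prop}
\begin{proof}
Put $d_n=\varphi_n-\Pi\varphi_n$. For $W\in V$, Lemma~\ref{lem-Q} shows
that $LW-QW$ is orthogonal to $V$. Hence
\begin{gather*}
\langle\varphi_n,W\rangle=\langle\varphi_{n+1},LW\rangle
=\langle\varphi_{n+1},QW\rangle+\langle d_{n+1},LW-QW\rangle,\\
\|LW-QW\|^2=\|W\|^2-\|QW\|^2 .
\end{gather*}
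Iterate the first identity $N$ times and apply the Cauchy--Schwarz
inequality to the error terms. By the second identity, the squared norms
of the vectors $(L-Q)Q^jW$ form a telescoping sum, which is at most
$\|W\|^2$. We obtain
$$|\langle\varphi_n,W\rangle|\leq\|\varphi_{n+N}\|\,\|Q^NW\|
+\|W\|\Big(\sum_{j>n}\|d_j\|^2\Big)^{1/2}.$$

Take $W=\Pi\varphi_n$, so that the left hand side is $\|W\|^2$. This
function has mean zero. Indeed, if $\chi$ is trivial then $V$ contains
the constants, and $W$ has the same mean as $\varphi_n$. If $\chi$ is
not trivial, then $W$ is odd under $z\mapsto\bar z$. Letting
$N\to\infty$ and using Lemma~\ref{lem-Q}, we get
$\|W\|^2\leq\sum_{j>n}\|d_j\|^2$. Therefore
$$\|\varphi_n\|^2=\|W\|^2+\|d_n\|^2\leq\sum_{j\geq n}\|d_j\|^2,$$
which is the tail of a convergent series.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main2}]
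If some spectral measure charges the circle of radius $r$, then
$H_r\neq0$. Choose $F\neq0$ and $\chi$ by Lemma~\ref{lem-sym}, and let
$u$ and $\varphi_n$ be given by Proposition~\ref{prop-wave}.
Theorem~\ref{thm-periodic} shows that
$\sum_n\dist(\varphi_n,V)^2<\infty$. By Proposition~\ref{prop-zero},
$\|\varphi_n\|\to0$. This contradicts $\|\varphi_n\|\to\|F\|$.

For the last assertion, note that the spectral projections of disks
centered at the origin commute with the Euclidean group. By Schur's
lemma, the spectrum of the translations in an irreducible
subrepresentation is a single circle or the origin. We have excluded
circles, and by ergodicity the origin gives only the constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A rule for placing scatterers is a map $\TT\mapsto\nu_\TT$ from $\Omega$
to complex Radon measures on $\R^2$ that is vaguely continuous and
commutes with translations. By unique ergodicity, all the $\nu_\TT$ have
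the same autocorrelation $\gamma$. We use Dworkin's argument
\cite{Dw}, in the form given in \cite{BL} for translation bounded
measures. It states that for $\psi\in C_c(\R^2)$, the function
$F_\psi(\TT)=(\psi*\nu_\TT)(0)$ has spectral measure
$$\sigma_{F_\psi}=|\hat\psi|^2\,\hat\gamma .$$
Choose $\psi$ so that $\hat\psi$ has no zero on the circle of radius
$r$. By Theorem~\ref{main2} this circle is null for $\sigma_{F_\psi}$,
and hence for $\hat\gamma$.
\end{proof}

We close with a heuristic explanation of the rings seen in
computations. The only loss of intensity used in the proof is
(\ref{eq-decay}), where the squared norm decays like $(\pi N)^{-1/2}$. A
supertile of order $N$ has $5^N$ tiles. This suggests that the apparent
rings of a sample with $M$ tiles fade only like $(\log M)^{-1/2}$, which
would be hard to distinguish numerically from a positive limit. We have
not proved such a rate.

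\end{document}
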